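\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Pr}{\operatorname{\bf Pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Perfect matchings and loose Hamilton cycles in biased hypergraph games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the $(1:b)$ Maker--Breaker game on the complete $k$-uniform hypergraph with $n$ vertices, the two players alternately claim one edge and $b$ edges. The threshold bias of a structure is the least $b$ for which Breaker can stop Maker from building it. For perfect matchings and $k\ge 3$ this is the game version of Shamir's problem, and even the order of magnitude of the threshold bias has been posed as an open problem.

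We show that for every $k\ge 3$ the threshold bias is $(1+o(1))\binom{n-1}{k-1}/\log n$, both for perfect matchings and for loose Hamilton cycles. So Breaker can do essentially no better than isolating a vertex, and the threshold bias is asymptotically the reciprocal of the threshold in the random hypergraph. Maker's strategy maintains a spread measure on the ways of completing her hypergraph, while the number of missing edges is driven to zero.
\end{abstract}

\maketitle

\section{Introduction}

A graph with an isolated vertex has no perfect matching. Erd\H{o}s and R\'enyi~\cite{ER} showed that in a random graph with an even number of vertices this is essentially the only obstacle. Since then, many spanning structures have been shown to appear as soon as the local obstacles to them disappear.

One can test the robustness of such a statement by replacing chance with an opponent, who takes edges away while the structure is being built. For matchings and Hamilton cycles in graphs the answer is well understood, because augmenting paths and rotations repair the damage that an opponent can do. Sparse hypergraphs have no comparable tools. We first recall what is known about them when there is no opponent.

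\subsection{Spanning structures in random hypergraphs}
Let $K_n^{(k)}$ be the complete $k$-uniform hypergraph on $n$ vertices, and let
\[
D=\binom{n-1}{k-1}
\]
be its vertex degree. A \textit{loose cycle} is a cyclic sequence of edges in which consecutive edges share exactly one vertex, called a \textit{junction}, the junctions are distinct, and all other pairs of edges are disjoint. It is a \textit{loose Hamilton cycle} if it covers every vertex. A perfect matching requires $k\mid n$ and a loose Hamilton cycle requires $(k-1)\mid n$. We always assume the relevant condition.

Shamir's problem asks for the edge probability at which a random subhypergraph of $K_n^{(k)}$ acquires a perfect matching. Johansson, Kahn and Vu~\cite{JKV} found the order of this threshold. Kahn~\cite{KahnHit,KahnAsym} showed that it is $(1+o(1))\log n/D$, and that the matching appears when the last isolated vertex disappears. For loose Hamilton cycles, see Dudek and Frieze~\cite{DF} and the recent hitting time theorem of Le\'on and Liu~\cite{LL}.

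\subsection{Biased Maker--Breaker games}
In the $(1:b)$ game on $K_n^{(k)}$, Maker (she) and Breaker (he) take turns to claim unclaimed edges. She claims one edge per move and he claims $b$. Maker wins if her edges contain a member of a prescribed family $\mathcal{T}$, and otherwise Breaker wins. The \textit{threshold bias} $b(\mathcal{T})$ is the least $b$ for which Breaker has a winning strategy. See~\cite{HKSS} for background.

If both players move at random, then Maker ends with a random hypergraph of density about $1/b$. This suggests that $b(\mathcal{T})$ should be the reciprocal of the threshold for $\mathcal{T}$, a prediction often called the Erd\H{o}s paradigm. It fails for some games, but it is remarkably accurate for the basic spanning structures in graphs. Chv\'atal and Erd\H{o}s~\cite{CE} proved that Breaker can isolate a vertex of $K_n$ when $b\ge(1+\eps)n/\log n$. Gebauer and Szab\'o~\cite{GS} matched this bound in the connectivity game, and Krivelevich did so for Hamilton cycles, and hence for perfect matchings.

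\begin{theorem}[\cite{Kri}]\label{thm:kri}
The threshold bias for building a Hamilton cycle in $K_n$ is $(1+o(1))n/\log n$.
\end{theorem}

Let $\cM$ and $\cL$ be the families of perfect matchings and of loose Hamilton cycles in $K_n^{(k)}$. Nenadov~\cite{Nen} recently transferred the threshold in Shamir's problem to a different type of game, the Picker--Chooser game. He singled out the following question, for $k=3$, as a challenging open problem.

\begin{question}[\cite{Nen}]\label{qs:main}
What is the order of magnitude of $b(\cM)$?
\end{question}

\subsection{Main results}
We answer Question~\ref{qs:main} for every $k$, including the leading constant, and we extend Theorem~\ref{thm:kri} to hypergraphs.

\begin{theorem}\label{thm:main}
For every fixed $k\ge 3$, both $b(\cM)$ and $b(\cL)$ equal $(1+o(1))D/\log n$.
\end{theorem}

Thus the Erd\H{o}s paradigm is asymptotically exact for both games. Almost all of the work lies on Maker's side.

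\begin{theorem}\label{thm:maker}
Let $k\ge3$ and $0<1/n\ll\eps,1/k$. If $b\le(1-\eps)D/\log n$, then Maker can build a perfect matching when $k\mid n$, and a loose Hamilton cycle when $(k-1)\mid n$, even if Breaker moves first.
\end{theorem}

Breaker's side is a routine adaptation of the argument in~\cite{CE}.

\begin{proposition}\label{prop:breaker}
Let $k\ge3$ and $0<1/n\ll\eps,1/k$. If $b\ge(1+\eps)D/\log n$, then Breaker can claim all edges at some vertex, even if Maker moves first.
\end{proposition}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Every member of $\cM$ or $\cL$ covers all vertices. So for each fixed $\eps>0$ and all large $n$, Theorem~\ref{thm:maker} and Proposition~\ref{prop:breaker} place the threshold bias between $(1-\eps)D/\log n$ and $\lceil(1+\eps)D/\log n\rceil$.
\end{proof}

\subsection{Spread measures against an opponent}
A probability measure on a family of sets is $q$-spread if every fixed set $S$ lies in the random member with probability at most $q^{|S|}$. Frankston, Kahn, Narayanan and Park~\cite{FKNP} showed that such a measure bounds the threshold of the family by $q$ times a logarithmic factor.

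Spread measures are central to the approach of Anastos and Chakraborti~\cite{AC} to Hamilton transversals in random subgraphs of Dirac graphs. They construct a spread measure by iterative absorption: the uncovered part is made smaller step by step, and it is kept random enough for the next step to work. They also secure an edge that resolves an exceptional obstacle separately, and use a spread measure only for the rest. Like them, we work with a spread measure, and our strategy loosely resembles both steps. However, a measure that is fixed in advance is of little use in a game, since Breaker can soon claim an edge in every member of its support. Our measure therefore changes after every move.

Several other ingredients have earlier sources. Counting the available structures and controlling the count by entropy goes back to~\cite{JKV}. Conditioning on an overrepresented element in order to regain spreadness is standard; see~\cite{ALWZ,GLMWZ}. The order in which Maker defends vertices comes from the box games of~\cite{CE,GS,FHK}. What we add is a switching lemma, which lets Maker use an overrepresented edge without ever owning it, and a cover-down step whose losses are summable.

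A different route to such games is to let Maker imitate a random graph and then apply a resilience theorem~\cite{FKN}. That reduction gives away a constant factor in the bias. We do not use it, nor do we use~\cite{FKNP} or the recent container methods of~\cite{CPP}. Apart from two textbook entropy inequalities, the proof is self-contained.

\subsection{Organization}
Section~\ref{sec:outline} outlines the strategy, treats two box games, and proves Proposition~\ref{prop:breaker}. Section~\ref{sec:switch} introduces families of completions and the switching lemma. Section~\ref{sec:opening} constructs the first such family. Section~\ref{sec:main} contains the cover-down step and the proof of Theorem~\ref{thm:maker}.

\subsection{Notation}
The vertex set is $V=[n]$. Logarithms are natural, $H(\cdot)$ is Shannon entropy, and $h(x)=-x\log x-(1-x)\log(1-x)$. We write $x\ll y$ if $x$ is sufficiently small in terms of $y$, and we ignore rounding where it does not matter. At any moment of the game, $d_B(v)$ is the number of Breaker's edges containing $v$. A \textit{round} is a move of Breaker followed by a move of Maker. If the strategy tells Maker to claim an edge that she already owns, she claims an arbitrary edge instead. For a sequence $F=(F_1,\ldots,F_m)$, we write $F_{-j}$ for the sequence with its $j$-th term omitted.

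\section{Proof outline and two box games}\label{sec:outline}

We describe the strategy for perfect matchings. A \textit{completion} is a sequence of $s$ edges which, together with some of Maker's edges, forms a perfect matching. Maker keeps a family $\cF$ of completions that avoid Breaker's edges. The family has density at least $e^{-gs}$ among all sequences of length $s$, where $g$ is a small constant. An opening of $O(n)$ rounds produces such a family with $s$ a small multiple of $n$. She wins if she can reach $s=0$.

To pass from $s$ to $s-1$, she claims edges that occur in members of $\cF$ and collects the shortened sequences. If she owned every edge, Han's inequality would give a new family of density $e^{-g(s-1)}$. We show that $O(\delta^{-1}\log n)$ well-chosen edges achieve this up to a factor $e^{-\delta}$. With $\delta=\sqrt{s/n}$, the total increase in $g$ is small, and so is Breaker's share of the board at the end.

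Meanwhile Breaker destroys members of $\cF$. If the uniform measure on $\cF$ is spread, then each of his moves destroys a tiny fraction. If it is not, then some edge $e$ is overrepresented, and conditioning on $e$ multiplies the density by a large constant. Maker cannot rely on getting $e$, so she distributes its $k$ vertices among $k$ different edges of the completion. The other vertices of these edges remain random. This costs a constant factor, which the conditioning more than pays for.

The vertices of $e$ are now \textit{anchors}, and each of them needs one prompt move. Deciding which anchor to serve first is a box game. It is the only place where the exact value of the bias matters.

\subsection{Breaker's box game}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:breaker}}]
Let $m=\lceil n/\log^2n\rceil$. Breaker maintains a set $S$ of vertices, initially empty. Before each of his moves, no edge of Maker meets $S$, and he owns every edge with at least two vertices in $S$.

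While $|S|<m$, he adds to $S$ two new vertices that lie in no edge of Maker, and claims all edges with at least two vertices in the enlarged set. This takes at most $2(m+1)\binom{n-2}{k-2}\le b$ edges. Maker's reply meets $S$ in at most one vertex. He removes that vertex from $S$, or an arbitrary one if there is none. Hence $|S|=m$ after $m$ such moves. Until then Maker has covered $o(n)$ vertices, so the new vertices always exist.

Next, for $j=m,m-1,\ldots,1$, he has $|S|=j$ and claims $\lfloor b/j\rfloor$ further edges at each vertex of $S$, or all remaining ones if there are fewer. After Maker's reply he removes one vertex as before. Since
\[
\sum_{j=1}^m\lfloor b/j\rfloor\ge b\log m-m\ge D,
\]
he obtains every edge at the last vertex of $S$.
\end{proof}

\subsection{Maker's box game}
For the rest of the paper, fix $k\ge3$, $\eps\in(0,1)$ and $b\le(1-\eps)D/\log n$, and let Breaker move first. We set
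\[
\sigma=\frac{(\eps/2)^{2k}}{100},\qquad C=\frac{e^{2k+2}}{\sigma},\qquad
0<\frac1n\ll\eta\ll\rho\ll\gamma\ll\frac1C,\qquad T=\rho^{1/3}n\log n.
\]
A vertex $v$ is \textit{attacked} if $d_B(v)\ge\eps D/10$. Since $Tb\le\rho^{1/3}nD$, during the first $T$ rounds
\begin{equation}\label{eq:budget}
\text{Breaker has at most $\gamma\tbinom nk$ edges, and at most $10k\rho^{1/3}n/\eps$ vertices are attacked.}
\end{equation}

Maker will declare certain vertices \textit{pending}, and later \textit{serve} them. The \textit{load} of a vertex $v$ is the number of edges claimed by Breaker in which, at the start of that move, $v$ was the only pending vertex. Her strategy will obey the following rules.
\begin{itemize}
\item[(P1)] A vertex becomes pending at most once, and it stays pending until it is served. Serving takes one move. At most $3\rho n$ vertices ever become pending.
\item[(P2)] When $v$ becomes pending, $d_B(v)\le\eps D/10+b$.
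\item[(P3)] If some vertex is pending at Maker's turn, she serves a pending vertex of largest load.
\end{itemize}

\begin{lemma}\label{lem:box}
As long as {\rm(P1)--(P3)} hold, every pending vertex $v$ has $d_B(v)\le(1-\eps/2)D$.
\end{lemma}
\begin{proof}
Let $v_1$ be pending, and let $t$ be the last round in which Breaker has moved. Let $J\ge1$ be maximal such that Maker served a vertex in each of the rounds $t-1,\ldots,t-J+1$, and call these vertices $v_2,\ldots,v_J$. By (P1) the $v_j$ are distinct, so $J\le n$. Let $\ell_j$ be the average load of $v_1,\ldots,v_j$ just after Breaker's move in round $t-j+1$.

An edge adds to at most one load. So just before that move, the average was at least $\ell_j-b/j$. If $j<J$, then (P3) shows that the load of $v_{j+1}$ was at least that of each of $v_1,\ldots,v_j$. Hence $\ell_{j+1}\ge\ell_j-b/j$. By the maximality of $J$, the vertices $v_1,\ldots,v_J$ had load zero before round $t-J+1$, so $\ell_J\le b/J$. Summing gives $\ell_1\le b(1+\log n)$.

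Every other edge of Breaker at $v_1$ was claimed before $v_1$ became pending, or contains a second vertex that has been pending. Therefore
\[
d_B(v_1)\le b(1+\log n)+\frac{\eps D}{10}+b+3\rho n\binom{n-2}{k-2}\le(1-\eps/2)D.\qedhere
\]
\end{proof}

\subsection{Entropy inequalities}
Both of the following can be found in~\cite{CT}.

\begin{theorem}[Han's inequality]\label{thm:han}
Let $X_1,\ldots,X_s$ be random variables with finite ranges, and let $1\le t\le s$. The average of $H((X_i)_{i\in I})$ over all $t$-sets $I\subseteq[s]$ is at least $\frac ts H(X_1,\ldots,X_s)$.
\end{theorem}

\begin{theorem}[Pinsker's inequality]\label{thm:pinsker}
If $X$ takes values in a finite set $\Omega$, then the total variation distance between its law and the uniform law on $\Omega$ is at most $\sqrt{(\log|\Omega|-H(X))/2}$.
\end{theorem}

\section{Completions and the switching lemma}\label{sec:switch}

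We treat the two games together. A \textit{target} is a perfect matching in the first game and a loose Hamilton cycle in the second. A \textit{row} is an element of $V^k$. A row with distinct entries is an ordered edge, and it is \textit{blocked} if Breaker owns that edge.

\begin{definition}[Completion]
A sequence $F=(F_1,\ldots,F_m)$ of rows is a completion if its $km$ entries are distinct, and there is a target $Q$ which contains the edges $F_1,\ldots,F_m$ and whose other edges all belong to Maker. In the cycle game we also require that the first and last entries of each $F_j$ are its two junctions in $Q$.
\end{definition}

If $F$ is a completion and Maker owns the edge $F_j$, then $F_{-j}$ is a completion. If the empty sequence is a completion, then Maker has won.

\begin{definition}[Systems and states]
A system is a non-empty family $\cF\subseteq\Omega_1\times\dots\times\Omega_m$ of completions, together with the sets $\Omega_j\subseteq V^k$. Each slot $j\in[m]$ has one of three types:
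\begin{itemize}
\item it is free if $\Omega_j=V^k$;
\item it is anchored if $\Omega_j$ consists of the $n^{k-1}$ rows that have a given vertex, the anchor, in a given position;
\item it is frozen if $\Omega_j$ consists of a single row.
\end{itemize}
No member of $\cF$ may have a blocked row in a free or anchored slot. The density of the system is $\alpha(\cF)=|\cF|/\prod_j|\Omega_j|$. A state is a system without frozen slots.
\end{definition}

Let $s(\cF)$ and $a(\cF)$ be the numbers of free and anchored slots. A vertex is \textit{floating} if it occurs in some member of $\cF$ and is not an anchor. For a slot $j$ and a row $r$, let
\[
\cF(j,r)=\{F_{-j}:F\in\cF,\ F_j=r\}.
\]
We measure its density in $\prod_{i\ne j}\Omega_i$. If $r$ is a most popular row in slot $j$, then this density is at least $\alpha(\cF)$.

\begin{definition}[Spread state and value]
A state $\cF$ is spread if $|\cF(j,r)|\le C|\cF|/|\Omega_j|$ for every slot $j$ and every row $r$. Given a rate $g\in[\gamma,2\gamma]$, the value of $\cF$ is
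\[
\val(\cF)=\log\alpha(\cF)+g\,s(\cF)-a(\cF).
\]
\end{definition}

So we need the spread condition only for single rows. Note that $\val(\cF)\ge0$ implies $\alpha(\cF)\ge e^{-gs(\cF)}$ and $a(\cF)\le s(\cF)$. We first check that Breaker can do little harm to a spread state.

\begin{lemma}\label{lem:delete}
Let $\cF$ be a spread state with $s\le2\rho n$ free slots and $a\le s$ anchors.
\begin{itemize}
\item[(i)] Deleting the members that acquire a blocked row in Breaker's next move decreases $\log\alpha(\cF)$ by at most $2Cks/(n\log n)+\min\{a,1\}$.
\item[(ii)] Deleting the members that contain a given floating vertex decreases $\log\alpha(\cF)$ by at most $4Cks/n$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $k!\,b\le kn^{k-1}/\log n$. A move of Breaker blocks at most $k!\,b$ rows, so each free slot accounts for at most a $Ck/(n\log n)$ fraction of $\cF$. An edge contains at most $k$ anchors, and it blocks $(k-1)!$ rows in the slot of each. So the anchored slots together account for at most a fraction $Ck!\,b/n^{k-1}\le Ck/\log n$.

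A floating vertex occupies a given position of a given slot in at most a $C/n$ fraction of $\cF$. It therefore occurs in at most a $2Cks/n$ fraction. Both parts now follow from $\log(1-x)\ge-2x$ for $0\le x\le1/2$.
\end{proof}

The next lemma is the main result of this section. The frozen row in it is allowed to be blocked.

\begin{lemma}[Switching lemma]\label{lem:switch}
Suppose that Breaker has at most $\gamma\binom nk$ edges. Let $\cF$ be a system with $s\ge1/(2\gamma)$ free slots and $\alpha(\cF)\ge e^{-2\gamma s}$. Let $r$ be the row in a frozen slot, and suppose that $d_B(v)\le(1-\eps/2)D$ for every entry $v$ of $r$.

Then there is a system $\cF^*$ with $\alpha(\cF^*)\ge\sigma\alpha(\cF)$ in which this slot and $k-1$ of the free slots have become anchored, with the $k$ entries of $r$ as anchors. The other sets $\Omega_j$ are unchanged, and each member of $\cF^*$ arises from a member of $\cF$ by permuting its entries.
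\end{lemma}
\begin{proof}
Put $\tau=(\eps/2)^k$ and $\xi=\sqrt{(k+1)\gamma}$, so that $\sigma=\tau^2/100$. Choose $F\in\cF$ uniformly at random. Independently, choose a uniformly random sequence $I=(i_2,\ldots,i_k,p,q)$ of $k+1$ distinct free slots, and let $F_I$ be the corresponding sequence of rows.

The rows of $F$ in the free slots have joint entropy at least $ks\log n+\log\alpha(\cF)\ge s(k\log n-2\gamma)$. By Theorem~\ref{thm:han},
\[
H(F_I)\ge H(F_I\mid I)\ge(k+1)(k\log n-2\gamma).
\]
By Theorem~\ref{thm:pinsker}, the law of $F_I$ is within total variation distance $\xi$ of the law of $k+1$ independent uniform rows.

For each $j=2,\ldots,k$, exchange the $j$-th entry of $r$ with the $j$-th entry of $F_{i_j}$. This produces $k$ new rows. Each contains exactly one entry of $r$, in the position that it had in $r$. Let $\cE_1$ be the event that none of them is blocked. If $F_I$ were uniform, the other entries of the new rows would be independent and uniform. Each new row would then be blocked with probability at most $(1-\eps/2)D\,(k-1)!/n^{k-1}\le1-\eps/2$, independently of the others. Hence
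\[
\Pr(\cE_1)\ge\tau-\xi.
\]
Observe also that replacing one frozen slot and $k-1$ free slots by $k$ anchored slots does not change $\prod_j|\Omega_j|$.

\smallskip
\textbf{Case I: perfect matchings.}
The new sequence is always a completion. Fix a value of $I$ for which at least $\sigma|\cF|$ members satisfy $\cE_1$. The exchanges now define an injective map, and we let $\cF^*$ be the image of these members.

\smallskip
\textbf{Case II: loose Hamilton cycles.}
For each $F\in\cF$, fix a cycle $Q$ that witnesses that $F$ is a completion. Deleting the edges $r$ and $F_{i_k}$ from $Q$ leaves two arcs. Let $\theta=\tau/10$, and consider three more events.
\begin{itemize}
\item[$\cE_2$:] Each arc contains at least $\theta s$ rows from free slots.
\item[$\cE_3$:] The rows $F_p$ and $F_q$ lie on different arcs.
\item[$\cE_4$:] Exchanging the last entries of $F_p$ and $F_q$ gives two unblocked rows.
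\end{itemize}
Given $F$, the slot $i_k$ is uniform among the $s$ free slots, so $\cE_2$ fails with probability at most $2\lceil\theta s\rceil/s\le3\theta$. The event $\cE_1\cap\cE_2$ is determined by $F,i_2,\ldots,i_k$. Given values for which it holds, and given any $p$, the event $\cE_3$ has probability at least $(\theta s-k)/s\ge\theta/2$. Finally, a uniform row is blocked with probability at most $\gamma$, so $\cE_4$ fails with probability at most $2\gamma+\xi$. All four events therefore hold with probability at least
\[
(\tau-\xi-3\theta)\frac{\theta}{2}-2\gamma-\xi\ge\frac{\tau^2}{50}=2\sigma.
\]

Suppose that they hold. The exchanges with $j<k$ move only vertices that lie in a single edge of $Q$, so they preserve the cycle structure. The exchange with $j=k$ reconnects the four ends of the two arcs. It gives either one loose Hamilton cycle or two disjoint loose cycles, one for each arc. In the latter case we also exchange the last entries of $F_p$ and $F_q$. These rows lie on different cycles, so this exchange merges the two cycles. In both cases the result is a completion, and it has no blocked row outside the remaining frozen slots.

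Fix a value of $I$ for which at least $2\sigma|\cF|$ members satisfy all four events. At least half of these members agree on whether the final exchange is needed. They all undergo the same permutation of entries, and we let $\cF^*$ be their image.
\end{proof}

It follows that a state which is not spread can be improved without making a move.

\begin{lemma}\label{lem:pin}
Suppose that Breaker has at most $\gamma\binom nk$ edges. Let $\cF$ be a state that is not spread and has $\val(\cF)\ge-1$. Suppose that $d_B(v)\le(1-\eps/2)D$ for every anchor and every floating vertex $v$. Then there is a state $\cF^*$ with the same number of slots such that
\[
\val(\cF^*)\ge\val(\cF)+2\qquad\text{and}\qquad s(\cF^*)<s(\cF).
\]
Every anchor of $\cF$ is an anchor of $\cF^*$, and every vertex occurring in $\cF^*$ occurs in $\cF$.
\end{lemma}
\begin{proof}
Let $s=s(\cF)$, and choose $j$ and $r$ with $|\cF(j,r)|>C|\cF|/|\Omega_j|$. Keep only the members with $F_j=r$, and freeze slot $j$. The resulting system $\cF_1$ satisfies
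\[
1\ge\alpha(\cF_1)>C\alpha(\cF)\ge Ce^{-gs-1}\ge e^{2-gs}.
\]
Thus $s\ge2/g\ge1/\gamma$. Since $s(\cF_1)\ge s-1$, we get $s(\cF_1)\ge1/(2\gamma)$ and $\alpha(\cF_1)\ge e^{-2\gamma s(\cF_1)}$.

Lemma~\ref{lem:switch} now gives a state $\cF^*$. If slot $j$ was anchored, then its anchor is an entry of $r$, so it is an anchor again. The number of free slots has dropped by $k-1$ or $k$, and the number of anchors has grown by at most $k$. So the value has grown by at least $\log(C\sigma)-gk-k\ge2$.
\end{proof}

\section{The opening}\label{sec:opening}

In this section Maker obtains her first state.

\begin{lemma}[Opening lemma]\label{lem:opening}
Maker has a strategy that obeys {\rm(P1)--(P3)}, makes $o(n)$ vertices pending, and within $O(n)$ rounds reaches a turn of hers at which the following hold. No vertex is pending, and there is a state $\cF$ with at most $2\rho n$ slots and $\val(\cF)\ge0$ at rate $g=\gamma$. No vertex occurring in $\cF$ is attacked or has been served.
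\end{lemma}
\begin{proof}
Implicit constants in this proof may depend on $\eta$.

\smallskip
\textbf{Step 1: The moves.}
A \textit{test} is a sequence of $k$ disjoint vertex sets, each of size $\eta n$. An edge \textit{crosses} the test if it meets each of these sets. There are at most $(k+1)^n\le e^{kn}$ tests.

Maker builds a \textit{defence}. In the matching game this is a matching, and all its vertices are called \textit{settled}. In the cycle game it is a collection of disjoint loose paths. Each path has two designated \textit{ends}, which are vertices of degree one in its first and last edges, and all its other vertices are called settled. A vertex is pending if it is attacked and not settled.

If some vertex is pending, Maker serves one of largest load, say $v$. She claims an edge $e\ni v$ whose other vertices are neither attacked nor in the defence, and adds $e$ to the defence. In the cycle game, if $v$ was an end, then $e$ extends that path and another vertex of $e$ becomes the end. If $v$ was not an end, then $e$ forms a new path whose ends are two vertices other than $v$. In all cases $v$ becomes settled.

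If no vertex is pending, she claims an edge that crosses as many as possible of the tests not yet crossed by her edges. The opening stops at the first turn of hers at which no vertex is pending and her edges cross every test.

During the first $n+2kn/\eta^k$ rounds, Breaker has $O(nD/\log n)$ edges. So only $o(n)$ vertices are attacked, and the defence has $o(n)$ vertices. Rules (P1)--(P3) hold. By Lemma~\ref{lem:box}, at least $\eps D/2$ edges at $v$ are not Breaker's, and only $o(D)$ of them contain a forbidden vertex. Hence $e$ exists.

Moreover, every test is crossed by at least $(\eta n)^k/2\ge\eta^k\binom nk$ edges that are not Breaker's. So a move of the second kind crosses at least an $\eta^k$ fraction of the remaining tests. There are thus at most $kn/\eta^k+1$ such moves, and $o(n)$ serving moves. The opening ends within the stated number of rounds.

\smallskip
\textbf{Step 2: Almost completing a typical sequence.}
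Let $V_0$ be the set of vertices outside the defence, so $|V_0|=n-o(n)$. Since no vertex is pending, neither a vertex of $V_0$ nor an end of a defence path is attacked.

Let $\cF_0$ be the family of sequences of $\rho n$ unblocked rows whose entries are distinct vertices of $V_0$. If we choose the rows one at a time, there are always at least $(1-k^2\rho-o(1))n^k$ choices. So $\cF_0$ has density at least $e^{-3k^2\rho^2n}$ in $(V^k)^{\rho n}$.

Fix $F\in\cF_0$. In the matching game, greedily choose disjoint edges of Maker inside $V_0$ that avoid the entries of $F$. Since her edges cross every test, this leaves an uncovered set $Z$ of fewer than $k\eta n$ vertices. Any partition of $Z$ into rows extends $F$ to a completion. In this game we put $J=Y=\emptyset$. For the cycle game we use the following claim.

\begin{claim}\label{clm:paths}
There are a set $J$ of at most $2\eta n$ slots and a collection of $P$ disjoint loose paths, where $\eta n\le P<3\eta n$, with the following properties. The paths consist of edges of Maker and all the rows $F_j$ with $j\notin J$. The first and last entries of each such row are junctions of its path. The set $Z$ of uncovered vertices lies in $V_0$ and has size $(k-2)P$. The set $Y$ of the $2P$ ends contains no settled vertex.
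\end{claim}
\begin{proof}
Start with the defence paths and the rows of $F$. View each row as a path whose ends are its first and last entries. To \textit{extend} a path is to add an edge of Maker formed by one end and $k-1$ uncovered vertices, one of which becomes the new end. Since her edges cross every test, among any $\eta n$ ends there is one at which we can extend, provided that $k\eta n$ vertices are uncovered.

First extend as many rows as possible once at their first entry, and then as many as possible once at their last entry. At least $n/2$ vertices stay uncovered, so all but $2\eta n$ rows are extended at both entries. Let $J$ be the set of slots of the other rows, and discard their paths.

There are now $P\ge\rho n/2$ paths and $S>(k-2)P$ uncovered vertices. Every loose path has $1\pmod{k-1}$ vertices, and $(k-1)\mid n$. Hence
\[
S-(k-2)P\equiv S+P\equiv0\pmod{k-1}.
\]
An extension decreases $S$ by $k-1$. Since $(k-2)P\ge k\eta n$, we can keep extending until $S=(k-2)P$.

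Finally, suppose that $P\ge3\eta n$. Take one end from each of $2\eta n$ different paths, split these ends into two equal sets, and add $k-2$ disjoint sets of $\eta n$ uncovered vertices. An edge of Maker that crosses this test joins two paths into one, and it preserves the identity $S=(k-2)P$. Repeat this until $P<3\eta n$.
\end{proof}

\textbf{Step 3: Forming the state.}
The sets $J,Y,Z$ depend on $F$, but each has size at most $3k\eta n$. So there are at most $e^{\sqrt\eta n}$ possible triples $(J,Y,Z)$. We keep only the members of $\cF_0$ with the most popular triple.

Next we fix at most $3\eta n$ \textit{extra rows}. In the matching game they form an arbitrary partition of $Z$. In the cycle game, pair up the vertices of $Y$ uniformly at random. Make each pair the first and last entries of a row, and fill the middle positions with the vertices of $Z$. For a given $F$, these rows join the paths of Claim~\ref{clm:paths} into a single cycle with probability
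\[
\prod_{j=2}^{P}\frac{2j-2}{2j-1}\ge\prod_{j=2}^P\frac{j-1}{j}\ge\frac1n.
\]
So some fixed choice works for at least a $1/n$ fraction of the remaining $F$, and we keep only those.

Delete the slots in $J$, which does not decrease the density, and append the extra rows as frozen slots. We obtain a system with at most $2\rho n$ slots. The logarithm of its density is at least
\[
-3k^2\rho^2n-\sqrt\eta\,n-\log n\ge-\gamma\rho n/4.
\]
No vertex occurring in it is settled, so none is attacked or has been served.

Apply Lemma~\ref{lem:switch} to the frozen slots one after another. Throughout, there are at least $0.9\rho n$ free slots, and the density is at least $\sigma^{3\eta n}e^{-\gamma\rho n/4}\ge e^{-\gamma\rho n/2}$. So the hypotheses of the lemma hold each time. The result is a state $\cF$ with
\[
\val(\cF)\ge-\gamma\rho n/2+0.9\gamma\rho n-3k\eta n\ge0.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:maker}}\label{sec:main}

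\subsection{The cover-down step}
Maker passes from $s$ slots to $s-1$ slots by building a new family $\cF'$ out of sets of the form $\cF(j,r)$. The next lemma shows that she makes steady progress until $\cF'$ is nearly as dense as Han's inequality predicts.

\begin{lemma}[Cover-down lemma]\label{lem:cover}
Let $s\ge2$, $g\in[\gamma,2\gamma]$ and $n^{-1/2}\le\delta\le1$. Let $\cF\subseteq(V^k)^s$ and $\emptyset\ne\cF'\subseteq(V^k)^{s-1}$ have densities $\alpha\ge e^{-gs}$ and $\alpha'\le e^{-g(s-1)-\delta}$. Then there are a slot $j$ and a row $r$ such that
\[
|\cF(j,r)\setminus\cF'|\ge\frac{\delta}{8k\log n}\,|\cF'|.
\]
\end{lemma}
\begin{proof}
Let $F$ be a uniformly random member of $\cF$. By Theorem~\ref{thm:han}, some slot $j$ satisfies $H(F_{-j})\ge\frac{s-1}{s}\log|\cF|$. Let $\phi=\Pr(F_{-j}\notin\cF')$. By first revealing whether $F_{-j}$ lies in $\cF'$, we get
\[
H(F_{-j})\le h(\phi)+(1-\phi)\log|\cF'|+\phi\log|\cF|.
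\]
Substituting $|\cF|=\alpha n^{ks}$ and $|\cF'|=\alpha'n^{k(s-1)}$ into these two inequalities gives
\begin{equation}\label{eq:entropy}
\Big(1-\phi-\frac1s\Big)\log\alpha-(1-\phi)\log\alpha'\le h(\phi)+\phi k\log n.
\end{equation}

Let $\phi_0=\delta/(4k\log n)$, and suppose that $\phi<\phi_0$. Then $1-\phi-1/s\ge0$, so the left side of~\eqref{eq:entropy} is at least
\[
-\Big(1-\phi-\frac1s\Big)gs+(1-\phi)\big(g(s-1)+\delta\big)=\phi g+(1-\phi)\delta\ge\frac\delta2.
\]
On the other hand, $h(\phi)\le\phi_0\log(e/\phi_0)\le\phi_0\log n$. So the right side is at most $(k+1)\phi_0\log n\le\delta/3$, a contradiction.

Hence at least $\phi_0|\cF|$ members have $F_{-j}\notin\cF'$. At least $\phi_0|\cF|/n^k$ of them share the same row $r$ in slot $j$. Since $|\cF|/n^k=(\alpha/\alpha')|\cF'|\ge e^{-g}|\cF'|\ge|\cF'|/2$, the lemma follows.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:maker}}]
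Maker first plays the opening of Lemma~\ref{lem:opening}. From then on she keeps a rate $g$, initially $\gamma$, and a state $\cF$, initially the one from that lemma. We write $s=s(\cF)$ and $\delta_s=\sqrt{s/n}$. The pending vertices are the anchors of $\cF$.

During certain periods, called \textit{stages}, she also keeps a second state $\cF'$ with $s-1$ free slots. Within a stage neither state has an anchor, and we put
\[
\Phi=\log\alpha(\cF')+gs.
\]
She maintains the following conditions before every move of either player.
\begin{itemize}
\item[(I1)] Every state that she keeps is spread and has no attacked floating vertex.
\item[(I2)] $\val(\cF)\ge0$. If Breaker is about to move and $\cF$ has an anchor, then $\val(\cF)\ge1$.
\item[(I3)] During a stage, $\Phi\ge0$. In particular, $\val(\cF')=\Phi-g\ge-1$.
\end{itemize}

\smallskip
\textbf{Repair.}
The following procedure requires no move. If every state that she keeps is spread, it does nothing. Otherwise she picks a state that is not spread, calls it $\cF$, and discards the other state if there is one. This ends any current stage. She then applies Lemma~\ref{lem:pin} repeatedly until $\cF$ is spread. The procedure terminates because the number of free slots decreases. If it does anything, then it ends with $\val(\cF)\ge1$. She runs Repair once immediately after the opening.

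\smallskip
\textbf{After a move of Breaker.}
She deletes from her states all members with a blocked row, increases $g$ by $2Ck/(n\log n)$, and runs Repair. Then she goes through the vertices that became attacked in this move, one at a time. If such a vertex is floating, she deletes all members containing it, increases $g$ by $4Ck/n$, and runs Repair.

Each deletion is applied to spread states. By Lemma~\ref{lem:delete}, the increase in $g$ makes up for the loss in $\val(\cF)$ and in $\Phi$. The only exception is a loss of at most $1$ in the first deletion when $\cF$ has an anchor, and (I2) allows for this. So (I1)--(I3) hold at Maker's turn. If a stage is still running, then $\Phi$ has not decreased.

\smallskip
\textbf{Maker's move.}
She first checks whether a stage is running and $\alpha(\cF')\ge e^{-g(s-1)-\delta_s}$. If so, she ends the stage, increases $g$ by $\delta_s/(s-1)$, and replaces $\cF$ by $\cF'$. This state has non-negative value at the new rate. Then she acts according to one of three cases.
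\begin{itemize}
\item[(a)] \textit{$\cF$ has an anchor.} Let $j$ be the slot of an anchor of largest load, and let $r$ be a most popular row in that slot. She serves the anchor by claiming $r$, and replaces $\cF$ by $\cF(j,r)$. The density does not decrease and one anchor disappears, so the value is now at least $1$.
\item[(b)] \textit{There is no anchor and no stage is running.} She claims a most popular row $r$ in slot $1$. If $s=1$, then the empty sequence is now a completion and she has won. Otherwise she starts a stage with $\cF'=\cF(1,r)$. Then $\Phi\ge\val(\cF)\ge0$.
\item[(c)] \textit{A stage is running.} She takes $j$ and $r$ from Lemma~\ref{lem:cover} with $\delta=\delta_s$, claims $r$, and adds $\cF(j,r)$ to $\cF'$. This increases $\Phi$ by at least $\delta_s/(10k\log n)$.
\end{itemize}
In each case $r$ occurs in a member of $\cF$, so it is not blocked and the move is legal. The shortened sequences are completions because she now owns $r$. No new floating vertex appears. She finishes by running Repair, after which (I1)--(I3) hold again.

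Note that $s\ge1$ until she wins. Indeed, a stage is only started when $s\ge2$. Also, Lemma~\ref{lem:pin} returns a state with an anchor and positive value, and such a state has a free slot.

It remains to check that the hypotheses of our lemmas hold during the first $T$ rounds, and that she wins before these rounds are over.

\smallskip
\textbf{The degrees of the anchors.}
The number of slots of $\cF$ never increases, and each move of type (a) removes one. So at most $2\rho n$ vertices are ever anchors. An anchor remains an anchor until it is served. Afterwards it occurs in no state, because the entries of a completion are distinct. Together with Lemma~\ref{lem:opening}, this gives (P1).

By (I1), a floating vertex $v$ always has $d_B(v)\le\eps D/10+b$. This gives (P2), and (P3) is part of the strategy. By Lemma~\ref{lem:box} and~\eqref{eq:budget}, the hypotheses of Lemma~\ref{lem:pin} on Breaker's edges hold whenever Repair is run.

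\smallskip
\textbf{The rate.}
However a stage ends, $s$ decreases. So there is at most one stage for each value of $s\le2\rho n$. By~\eqref{eq:budget}, the total increase in $g$ during the first $T$ rounds is at most
\[
T\cdot\frac{2Ck}{n\log n}+\frac{10k\rho^{1/3}n}{\eps}\cdot\frac{4Ck}{n}+\sum_{s=2}^{2\rho n}\frac{\delta_s}{s-1}
\le\frac{42Ck^2\rho^{1/3}}{\eps}+6\sqrt\rho\le\gamma.
\]
Thus $g\in[\gamma,2\gamma]$ throughout.

\smallskip
\textbf{The length of the game.}
Maker makes a move of type (c) only when $0\le\Phi<g-\delta_s<1$. Since $\Phi$ never decreases within a stage, a stage contains at most $10k\delta_s^{-1}\log n+1$ such moves. The opening and the moves of types (a) and (b) take $O(n)$ rounds in total. Hence the number of rounds that can be played without her winning is at most
\[
O(n)+10k\log n\sum_{s=1}^{2\rho n}\sqrt{n/s}\le O(n)+30k\sqrt\rho\,n\log n<T.
\]
So she can follow the strategy until she wins.
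\end{proof}

\section{Concluding remarks}
Since $\rho$ may be taken arbitrarily small, Maker wins both games in $o(n\log n)$ rounds. We do not know whether $O(n)$ rounds suffice at this bias. Our strategy is also far from efficient, because it stores exponentially large families.

The switching lemma uses the fact that the missing edges are vertex-disjoint, so that a single move deals with an anchor. It does not cover structures in which every vertex needs several edges. Two natural next cases are tight Hamilton cycles and the game version of the Hamilton transversals of~\cite{AC}, played on $n$ coloured copies of $K_n$. We leave both open.

\end{document}
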